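\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}

\begin{document}

\title{The Hirsch Conjecture fails in dimension nine}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known non-Hirsch polytopes of small dimension come from $5$-prismatoids through the strong $d$-step theorem, which spends one dimension on each additional vertex of the prismatoid. Matschke, Santos and Weibel reached dimension $20$ in this way, and the current record is $19$. We replace that theorem by a construction whose dimension does not depend on the size of the prismatoid. It gives the following:
\begin{itemize}
\item There are $9$-polytopes with $n$ facets and diameter at least $(17/16-o(1))n$. The Hirsch Conjecture is false in every dimension $d\ge 9$.
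\item For every $d\ge3$, the largest asymptotic ratio of diameter to number of facets increases by at least $1/16$ from dimension $d$ to dimension $d+2$.
\end{itemize}
\medskip
\noindent\textbf{Mathematics Subject Classification:} 52B05, 52B11, 90C05
\end{abstract}

\section{Introduction}

\paragraph*{The Hirsch Conjecture in small dimension.}
Let $\Delta(d,n)$ be the largest diameter of the graph of a (bounded) $d$-polytope with $n$ facets. The Hirsch Conjecture asserted that $\Delta(d,n)\le n-d$. This is true for $d\le3$~\cite{Klee}. Santos~\cite{Santos} disproved it in dimension $43$, Matschke, Santos and Weibel~\cite{MSW} in dimension $20$, and Swirszcz et al.~\cite{Swirszcz} in dimension $19$. To our knowledge no counter-example of smaller dimension has been found. A large list of topological candidates was recently shown to be non-realizable by Chen and Wiebe~\cite{ChenWiebe}.

The same authors report that OpenAI has announced polytopes of superpolynomial diameter. We know that work only through~\cite{ChenWiebe} and do not use it. Since $\Delta(d,n)\le 2^{d-3}n$ for $d\ge3$~\cite{Larman}, the dimension of such a family tends to infinity, whereas our concern is with small fixed dimension.

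\paragraph*{Prismatoids and spindles.}
A \emph{prismatoid} is a polytope whose vertices all lie in two parallel facets, and its \emph{width} is the distance between these facets in the dual graph. The polar object is a \emph{spindle}: it has two vertices, the \emph{apexes}, such that every facet contains exactly one of them. The three counter-examples above are obtained from the case $d=5$ of the strong $d$-step theorem.

\begin{theorem}[Santos~\cite{Santos}]\label{thm:dstep}
A $d$-prismatoid with $n$ vertices and width $l>d$ gives rise to a non-Hirsch polytope of dimension $n-d$.
\end{theorem}

This ties the dimension of the counter-example to the size of the prismatoid, and the records $20$ and $19$ come from prismatoids with $25$ and $24$ vertices. Large prismatoids can be much wider. Width $\Omega(\sqrt n)$ was obtained in~\cite{MSW}, and Davies et al.~\cite{Davies} found $5$-prismatoids with $16k+24$ vertices and width at least $k+5$. The resulting polytopes exceed the Hirsch bound by a factor tending to $17/16$, but their dimension is $16k+19$.

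\paragraph*{Diameters in fixed dimension.}
The maximum $\Delta(d,n)$ is attained by a simple polytope and is non-decreasing in $n$. Connected sums of simple polytopes give
\[
\Delta(d,n_1+n_2-d)\ge\Delta(d,n_1)+\Delta(d,n_2)-1;
\]
see~\cite{HoltKlee,KimSantos}. By Fekete's lemma the limit
\[
s(d):=\lim_{n\to\infty}\frac{\Delta(d,n)}{n}
\]
exists. If $s(d)>1$ then the Hirsch Conjecture fails in dimension $d$. One has $s(3)=2/3$~\cite{Klee}, and $s(d)\ge1$ for $d\ge7$ by the following result.

\begin{theorem}[Fritzsche and Holt~\cite{FritzscheHolt} for $d\ge8$, Holt~\cite{Holt} for $d=7$]\label{thm:sharp}
If $n>d\ge7$ then $\Delta(d,n)\ge n-d$.
\end{theorem}

\paragraph*{Main results.}
We show that wide prismatoids can be exploited without raising the dimension along with their size.

\begin{theorem}\label{thm:main}
For every $d\ge3$ we have $s(d+2)\ge s(d)+\frac1{16}$.
\end{theorem}

Induction from $s(7)\ge1$ and $s(8)\ge1$ gives:

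\begin{corollary}\label{cor:nine}
For every $d\ge7$,
\[
s(d)\ge 1+\frac1{16}\left\lfloor\frac{d-7}{2}\right\rfloor .
\]
In particular $\Delta(9,n)\ge(17/16-o(1))n$, and the Hirsch Conjecture is false in every dimension $d\ge9$.
\end{corollary}

The proof has two ingredients.
\begin{itemize}
\item In Section~\ref{sec:spindle} we describe a spindle in which almost all facets come from the edges of two polygons, and whose apexes are at distance about $1/16$ of the number of facets. This section contains no new bound. It is a version of the result of~\cite{Davies} in a form that is stable under the perturbations we need. It rests on Santos' incidence pattern with $4+4$ cells, and on the independent rescaling of two coordinate planes used in~\cite{MSW}.
\item Section~\ref{sec:apex} contains the new construction. We replace an apex by a chain of copies of a $d$-polytope of large diameter. Two further dimensions are reserved for the polygon, and the facets of the copies, seen from far away, become its edges.
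\end{itemize}
Each facet then contributes twice to the diameter: about $s(d)$ in the chain and $1/16$ in the spindle. The two parts are joined in Section~\ref{sec:proof}.

Dimensions $4$ to $8$ remain open. Our polytopes also have very many facets, so they do not improve on the smallest known number of facets of a counter-example.

\paragraph*{Conventions.}
A \emph{route} in a polyhedron is a curve that follows a path of its graph without repeating vertices. It may begin and end inside edges, including unbounded ones. It consists of \emph{pieces}, one in each edge used, and consecutive pieces meet at vertices. An inequality is \emph{tight on a piece} if it is tight at all its points. In a $D$-dimensional polyhedron at least $D-1$ of the defining inequalities are tight on every piece. If a continuous function goes from $a$ to $b$ along a route, then it does so along a subroute on which it stays between $a$ and $b$: stop at the first visit to $b$, and start at the last visit to $a$ before that.

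\section{A spindle built from two polygons}\label{sec:spindle}

\subsection{A polygon with gates}\label{sub:polygon}

Let $\gamma=10^{-4}$, $\eta=10^{-3}$ and $N\ge2$. We define a polygon with $8N$ edges that is close to the square $[-1,1]^2$. For each of the four sides of the square choose $N$ distinct parameters $\xi\in(-0.6,-0.4)$ and $N$ distinct parameters $\xi\in(0.4,0.6)$. Associate to them the vectors
\[
\bigl(\pm(1-\gamma\xi^2),\,2\gamma\xi\bigr)
\qquad\text{or}\qquad
\bigl(2\gamma\xi,\,\pm(1-\gamma\xi^2)\bigr),
\]
the first for the right and left sides and the second for the top and bottom. Call these vectors $n_1,\dots,n_{8N}$, and let $\Pi\subset\R^2$ be defined by the inequalities
\begin{equation}\label{eq:walls}
n_i\cdot y\le1,
\end{equation}
which we call \emph{walls}.

On the right side, the vector with parameter $\xi'$ has scalar product $1+\gamma\xi^2-\gamma(\xi-\xi')^2$ with $(1,\xi)$. The vectors of the other sides have scalar product less than $1$ with it. Hence every wall defines an edge of $\Pi$, and the edges with consecutive parameters $\xi,\xi'$ meet where $y_2/y_1=(\xi+\xi')/2$. Moreover $|y_1|,|y_2|\le1+2\gamma$ on $\Pi$, and $y_1\ge1-2\gamma$ on the edges of the right side. The other sides behave in the same way.

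The edges form eight \emph{half-sides} of $N$ edges each. Going from the corner to the middle of the side, we \emph{label} the walls of a half-side
\[
0,-1,\dots,-(N-1)\ \text{ on the right and left},\qquad
0,1,\dots,N-1\ \text{ on the top and bottom}.
\]

Next we introduce a variable $q\in\R^2$ and eight linear inequalities, the \emph{gates}:
\begin{equation}\label{eq:gates}
20|q_2|+|y_1|\le1+\eta,\qquad |q_1|+|y_2|\le1+\eta .
\end{equation}
The first four are \emph{of the first kind} and the others \emph{of the second kind}. A vector $x\in\R^2$ is \emph{flat} if $|x_2|\le|x_1|/4$, and \emph{steep} if $|x_1|\le|x_2|/4$. A solution $(y,q)$ is \emph{locked} if at least four walls and gates in total are tight at it, or if at least two gates and a wall with non-zero label are tight at it.

\begin{lemma}\label{lem:gates}
There is a $\kappa>0$, depending on $\Pi$, such that the following holds for every solution $(y,q)$ of \eqref{eq:walls} and \eqref{eq:gates} with right-hand sides changed by at most $\kappa$.
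\begin{enumerate}
\item[(a)] At most two walls are tight, and their labels differ by at most one. If $y$ is flat then all tight walls have label $-(N-1)$. If $y$ is steep then they have label $N-1$.
\item[(b)] If $|y|\le\kappa$ no wall is tight, and if $|q|\le\kappa$ no gate is tight. If some wall is tight then at most three gates are tight.
\item[(c)] If $(y,q)$ is locked then either $q$ is flat and no tight wall has positive label, or $q$ is steep and no tight wall has negative label.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove this for $\kappa=0$, with strict inequalities in the conclusions ``flat'' and ``steep'' of (c). That is enough. Indeed, counter-examples with $\kappa\to0$ would have a subsequence with a constant set of tight inequalities converging to an unperturbed solution, and these inequalities would be tight at the limit.

Part (a) follows from the description of the vertices of $\Pi$. Put $H_j=1+\eta-|y_j|$. Then $H_j\ge\eta/2$ on $\Pi$. So a gate of the first kind is tight only if $20|q_2|=H_1>0$, at most two of them are tight, and two are tight only if $y_1=0$. The same holds for the second kind, with $|q_1|=H_2$ and $y_2=0$. This gives (b).

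For (c), note that at least two gates are tight at a locked point.

Suppose a wall with negative label is tight. By (a), no tight label is positive. We have $|y_1|\ge1-2\gamma$ and $|y_2|\le0.6|y_1|$, so $H_1\le2\eta$ and $H_2\ge1/3$. Since $y_1\ne0$, a gate of the second kind is tight. Thus $|q_1|\ge1/3$ and $|q_2|\le\eta/10$, and $q$ is flat.

Suppose a wall with positive label is tight. In the same way $H_2\le2\eta$, $H_1\ge1/3$, and a gate of the first kind is tight. Thus $|q_2|\ge1/60$ and $|q_1|\le2\eta<1/240$, and $q$ is steep.

In the remaining case four inequalities are tight and all tight walls have label $0$. If some wall is tight then $y_1,y_2\ne0$. So exactly one gate of each kind is tight, and two walls are. Then $y$ is one of the four corners of $\Pi$, where $H_1,H_2\in[\eta/2,2\eta]$. If no wall is tight then four gates are, so $y=0$ and $H_1=H_2$. In both cases $|q_2|/|q_1|=H_1/(20H_2)\le1/5$, and $q$ is flat.
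\end{proof}

\subsection{Two copies of it}\label{sub:two}

Let $d\ge3$. Suppose we are given linear forms $L_i$ on $\R^{d-1}$ and constants $c_i\ge0$, one for each wall, and parameters $\eps,\delta,M>0$. Let $K$ be the set of $(y,q,r,t)\in\R^2\times\R^2\times\R^{d-3}\times\R$ satisfying
\begin{equation}\label{eq:K}
\begin{aligned}
n_i\cdot y+\eps L_i(q,r)&\le t+\delta c_i &&(\text{walls}),\\
20|q_2|+|y_1|,\ \ |q_1|+|y_2|&\le(1+\eta)t+\delta M &&(\text{gates}),\\
|r_j|&\le t+\delta M &&(\text{box}).
\end{aligned}
\end{equation}
Write $\bar x$ for the vector $x\in\R^2$ with its two coordinates exchanged. We define
\begin{equation}\label{eq:X}
X=\bigl\{(x_1,x_2,x_3,\alpha):\ (x_1,x_2,x_3,\alpha)\in K,\ \ (x_2,\eps\bar x_1,\eps^2x_3,1-\alpha)\in K\bigr\},
\end{equation}
where $x_1,x_2\in\R^2$ and $x_3\in\R^{d-3}$. This is a $(d+2)$-polytope with at most $16N+4d+4$ facets. For $\delta=0$ it becomes a spindle with apexes at $\alpha=0$ and $\alpha=1$. We call the two groups of inequalities in \eqref{eq:X} those of $A$ and those of $B$, in this order. For $0<\alpha<1$ we put $\theta=\alpha/(1-\alpha)$.

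\begin{proposition}\label{prop:spindle}
Let $\eps$ be sufficiently small, depending on $\Pi$ and the $L_i$. Let $M$ be arbitrary, and let $\delta$ be sufficiently small, depending on all the other data. Then every route in $X$ along which $\theta$ goes from $\eps^{1/2}$ to $\eps^{-3/2}$ contains at least $N-1$ vertices with $\theta$ in this range.
\end{proposition}

\begin{proof}
We may assume that $\theta$ stays in the range. Put
\[
(y,q,r)=\frac{(x_1,x_2,x_3)}{\alpha},\qquad
(y',q',r')=\frac{(x_2,\eps\bar x_1,\eps^2x_3)}{1-\alpha}.
\]
The gates and boxes bound these vectors independently of $\eps$. Hence Lemma~\ref{lem:gates} applies to $(y,q)$ with the inequalities of $A$, and to $(y',q')$ with those of $B$. We have
\begin{equation}\label{eq:link}
y'=\theta q,\qquad q'=\eps\theta\,\bar y,\qquad r'=\eps^2\theta\, r.
\end{equation}
So $r'$ is small and no box inequality of $B$ is tight. At most $d-3$ box inequalities of $A$ are tight. Therefore \emph{at least four walls and gates are tight on every piece}.

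Let $\theta_0=\eps^{-1/2}$. Call a point \emph{early} if $\theta<\theta_0$ and \emph{late} if $\theta>\theta_0$. By \eqref{eq:link} and Lemma~\ref{lem:gates}(b):
\begin{itemize}
\item gates of $A$ are tight only at early points, and gates of $B$ only at late points;
\item consequently two walls of $A$ and two walls of $B$ are tight whenever $\theta=\theta_0$;
\item no wall of $B$ is tight at the start of the route, and no wall of $A$ at its end.
\end{itemize}

An \emph{entrance} is a point where $(y,q)$ is locked and a wall of $B$ is tight. An \emph{exit} is a point where $(y',q')$ is locked and a wall of $A$ is tight. Entrances are early and exits are late. Let $f$ be the label of a tight wall of $A$, or $0$, and let $g$ be the label of a tight wall of $B$, or $0$. At an entrance we require $g$ to be the label of a tight wall, and at an exit we require this of $f$. By \eqref{eq:link} and parts (a) and (c) of Lemma~\ref{lem:gates}, the pair $(f,g)$ lies in
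\begin{align*}
E^-&=\{f\le0,\ g=-(N-1)\}\cup\{f\ge0,\ g=N-1\}&&\text{at an entrance},\\
E^+&=\{f=N-1,\ g\le0\}\cup\{f=-(N-1),\ g\ge0\}&&\text{at an exit}.
\end{align*}
Every point of $E^-$ differs from every point of $E^+$ by at least $N-1$ in some coordinate.

We use the following observation.
\begin{itemize}
\item[$(*)$] Starting from an early point with no tight wall of $B$, the next point with a tight wall of $B$ is an entrance, and it precedes the next visit to $\theta_0$. Going backwards from a late point with no tight wall of $A$, the first point with a tight wall of $A$ is an exit.
\end{itemize}
Indeed, in the first case such a point is reached no later than $\theta_0$. On the piece leading to it no wall or gate of $B$ is tight, so four walls and gates of $A$ are. The second case is symmetric.

By $(*)$ there is a first exit $z^+$, and there is a last entrance $z^-$ before it. Let $e_1,\dots,e_p$ be the pieces between $z^-$ and $z^+$. For each of them let $f(e_j)$ be the label of some wall of $A$ that is tight on $e_j$, or $0$ if there is none. Define $g(e_j)$ in the same way for $B$. By $(*)$ and the choice of $z^\pm$, a wall of $B$ is tight on $e_1$ and a wall of $A$ is tight on $e_p$. Thus $(f(e_1),g(e_1))\in E^-$ and $(f(e_p),g(e_p))\in E^+$.

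It remains to show that $f$ and $g$ change by at most one from each piece to the next, since then $p-1\ge N-1$. Suppose that $f$ changes by more than one at a vertex $z$. By Lemma~\ref{lem:gates}(a), one of the two pieces at $z$, say $e$, has no tight wall of $A$, while a wall of $A$ with non-zero label is tight at $z$. At least two gates are tight on $e$, and they all belong to the same copy.
\begin{itemize}
\item If they belong to $B$, then four walls and gates of $B$ are tight on $e$. So $z$ is an exit.
\item If they belong to $A$, then $(y,q)$ is locked at $z$. By Lemma~\ref{lem:gates}(b) there are at most three of them, so a wall of $B$ is tight on $e$. So $z$ is an entrance.
\end{itemize}
Both cases contradict the choice of $z^\pm$. The argument for $g$ is symmetric.
\end{proof}

\section{Replacing an apex by a chain of polytopes}\label{sec:apex}

The aim of this section is to choose $\Pi$, the $L_i$ and the $c_i$ so that it takes many steps to get away from $\alpha=0$ and from $\alpha=1$.

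\begin{proposition}\label{prop:apex}
Let $P$ be a simple $d$-polytope with $m-d$ facets and diameter $\lambda$, where $d\ge3$. Let $k\ge1$, and put
\[
N=k^2(k+1)m,\qquad
w=\frac{(8k^3-k^2)(\lambda-1)}{1+(\lambda-1)/(km-2)} .
\]
There are a polygon $\Pi$ as in Section~\ref{sub:polygon}, linear forms $L_i$, constants $c_i\ge0$ and a number $t^*>0$ such that the polyhedron
\[
R=\{(y,z,t)\in\R^2\times\R^{d-1}\times\R:\ n_i\cdot y+L_i(z)\le t+c_i,\ \ i=1,\dots,8N\}
\]
has the following properties. The minimum of $t$ on $R$ is $0$, the set $R\cap\{t\le t^*\}$ is bounded, and every route from $t=0$ to $t=t^*$ contains at least $w$ vertices with $t\le t^*$.
\end{proposition}

\subsection{A polytope as the graph of a convex function}

Let $u$ and $v$ be vertices of $P$ at distance $\lambda$. Cut off $u$, and rename as $u$ the new vertex that misses a chosen old facet through $u$. This does not bring $u$ closer to $v$. Do it once for each of the $d$ original facets through $u$. From now on, then, $P$ has $m$ facets, the distance from $u$ to $v$ is at least $\lambda$, and the sets $U$ and $V$ of facets through $u$ and $v$ are disjoint.

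We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants.

\begin{lemma}\label{lem:function}
There are a number $\rho\in(0,1)$ and affine functions $g_i=\ell_i-b_i$ on $\R^{d-1}$, one for each facet of $P$, with $\ell_i$ linear and $b_i\ge0$, such that $g:=\max_i g_i$ satisfies $g(\zeta)\asymp|\zeta|$ and the following holds. Call $(\zeta,\tau)$ \emph{admissible} if $\tau>0$ and $g(\zeta)\le(1+\rho)\tau$, and let
\[
I(\zeta,\tau)=\{i:\ g_i(\zeta)\ge(1-\rho)\tau\}.
\]
\begin{enumerate}
\item[(a)] If $(\zeta,\tau)$ is admissible, the facets in $I(\zeta,\tau)$ have a common vertex in $P$. They belong to $U$ if $\tau\le\rho$, and to $V$ if $\tau\ge1/\rho$.
\item[(b)] If $(\zeta,\tau)$ and $(\zeta',\tau')$ are admissible, $\tau\le\rho$, $\tau'\ge1/\rho$, and $\zeta'$ is a positive multiple of $\zeta$, then $|I(\zeta,\tau)|+|I(\zeta',\tau')|\le d$.
\end{enumerate}
\end{lemma}

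\begin{proof}
Send to infinity a hyperplane that separates $v$ from the other vertices of $P$. The part of $P$ containing $u$ becomes a polyhedron $E$ with a simplicial recession cone, and its unbounded facets are those in $V$. Choose coordinates $(\zeta,\tau)$ so that $u$ is the origin and the unique minimum of $\tau$ on $E$, and so that the $\tau$-axis points into the interior of the recession cone.

Then $E=\{\tau\ge g(\zeta)\}$, where the $g_i$ describe the facets. We have $b_i\ge0$, with equality exactly for $i\in U$. Since $g$ is convex and piecewise linear with unique minimum $g(0)=0$, we have $g(\zeta)\asymp|\zeta|$. The polyhedron $E$ is simple, also at infinity. So none of this changes under a small perturbation of the $\ell_i$, and we take them generic.

If (a) failed for every $\rho$, there would be counter-examples with $\rho\to0$, with a constant set $I$, and with $\tau$ converging in $[0,\infty]$.
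\begin{itemize}
\item If the limit of $\tau$ is positive and finite, a limit point of $(\zeta,\tau)$ lies on all the facets of $E$ in $I$.
\item If $\tau\to0$, then $\zeta\to0$. So $b_i=0$ for $i\in I$, that is, $I\subseteq U$.
\item If $\tau\to\infty$, a limit point of $(\zeta/\tau,1)$ is a recession direction of every facet in $I$. So $I\subseteq V$.
\end{itemize}
None of these cases gives a counter-example, which proves (a).

For (b) take again counter-examples with $\rho\to0$ and constant sets $I\subseteq U$ and $I'\subseteq V$. Both sets are non-empty, since $|U|=|V|=d$. A limit point of $\zeta/|\zeta|$ is a non-zero vector on which the $\ell_i$ with $i\in I$ agree, and on which the $\ell_i$ with $i\in I'$ agree. These are $|I|+|I'|-2\ge d-1$ generic linear conditions on $\R^{d-1}$, because $I\cap I'=\emptyset$. This is impossible.
\end{proof}

\subsection{Placing copies along the polygon}

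In counterclockwise order, each half-side of $\Pi$ will consist of $k$ repetitions of the following pattern:
\begin{itemize}
\item a \emph{buffer} of $km$ walls;
\item a \emph{gap} of $k^2$ \emph{blocks}, each with $m$ walls indexed by the facets of $P$.
\end{itemize}
This makes $N$ walls per half-side. In total there are $8k$ buffers, $8k$ gaps and $T=8k^3$ blocks. Number the blocks $b=1,\dots,T$ in $k^2$ consecutive \emph{rounds}, each round containing one block from every gap.

First choose, in the required order, the parameters $\xi$ of all buffer walls and one provisional parameter for each block $b$. Let $\bar n_b$ be the vector given by the provisional parameter. The buffer walls alone define a polygon $\Pi_0$. Each gap corresponds to a vertex of $\Pi_0$, namely the one between the two neighbouring buffers. The \emph{zone} of the gap is the interior of the cone over the two edges of $\Pi_0$ at this vertex. The \emph{sector} of a buffer is the closed cone over its $km-2$ edges other than the first and the last. Zones and sectors alternate around the origin and cover the plane.

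The buffer vectors and the $\bar n_b$ are in strictly convex position. Hence $\bar n_b\cdot y<1$ at all vertices of $\Pi_0$ except the one corresponding to the gap of $b$. Let us say that $y$ is \emph{far from $b$} if it is not in the zone of that gap. Then there is a $\mu>0$ such that
\[
\bar n_b\cdot y\le1-\mu\qquad\text{for all $b$ and all $y\in\Pi_0$ far from $b$.}
\]
Now choose the $m$ parameters of block $b$ distinct, and so close to the provisional one that the order is respected and $|(n_i-\bar n_b)\cdot y|\le\mu\rho$ for $y\in\Pi_0$. This defines $\Pi$.

Let $\Lambda$ be large. From here on, constants in $\asymp$ and $O(\cdot)$ may depend on everything chosen so far, but not on $\Lambda$. The polyhedron $R$ is defined by
\begin{align}
n_i\cdot y&\le t&&\text{for a buffer wall},\label{eq:buffer}\\
\Lambda^{4b+1}g_i\bigl(z/\Lambda^{2b+1}\bigr)&\le t-n_i\cdot y+\Lambda^{4b}&&\text{for a wall of block $b$}.\label{eq:block}
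\end{align}
In \eqref{eq:block}, $g_i$ is the function of the facet of $P$ that indexes the wall. These inequalities have the form required in Proposition~\ref{prop:apex}. For a buffer wall $L_i=0$ and $c_i=0$, and for a wall of block $b$,
\[
L_i=\Lambda^{2b}\ell_i,\qquad c_i=\Lambda^{4b}+\Lambda^{4b+1}b_i .
\]
The origin lies in $R$. By \eqref{eq:buffer} we have $t\ge0$ and $y\in t\Pi_0$ on $R$. By \eqref{eq:block},
\begin{equation}\label{eq:zbound}
|z|=O\bigl(\Lambda^{2b}+\Lambda^{-2b}t\bigr)\qquad\text{for every }b.
\end{equation}
Thus $R\cap\{t\le t^*\}$ is bounded, where we take $t^*=\Lambda^{4T+2}$.

Consider a point of $R$ with $y$ far from $b$, and put
\begin{equation}\label{eq:tau}
\zeta_b=\frac{z}{\Lambda^{2b+1}},\qquad
\tau_b=\frac{t-\bar n_b\cdot y+\Lambda^{4b}}{\Lambda^{4b+1}}\asymp\frac{t+\Lambda^{4b}}{\Lambda^{4b+1}} .
\end{equation}
For a wall of block $b$ we have $|(n_i-\bar n_b)\cdot y|\le\mu\rho t\le\rho(t-\bar n_b\cdot y)$. So \eqref{eq:block} bounds $g_i(\zeta_b)$ by a number between $(1-\rho)\tau_b$ and $(1+\rho)\tau_b$. We conclude:
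\begin{equation}\label{eq:adm}
\text{$(\zeta_b,\tau_b)$ is admissible, and the tight walls of block $b$ lie in $I(\zeta_b,\tau_b)$.}
\end{equation}

\subsection{The length of routes}

The first lemma says that moving $y$ from one zone to another is expensive.

\begin{lemma}\label{lem:buffer}
Let $\Lambda$ be sufficiently large. A route in $R\cap\{t>0\}$ along which $y$ goes from one zone to a different one contains at least $km-2$ complete edges of $R$ on which $y$ is in no zone.
\end{lemma}

\begin{proof}
We claim that at most $d$ of the inequalities \eqref{eq:block} are tight at a point with $y$ in a sector. Such a $y$ is far from every block. If only one block has tight walls, the claim follows from \eqref{eq:adm} and Lemma~\ref{lem:function}(a).

If block $b$ has a tight wall then $g(\zeta_b)\asymp\tau_b$, so $|z|\asymp\Lambda^{2b}+\Lambda^{-2b}t$. If this happens for two blocks $a<b$, then
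\[
\Lambda^{2a}+\Lambda^{-2a}t\asymp\Lambda^{2b}+\Lambda^{-2b}t,
\qquad\text{which forces}\qquad t\asymp\Lambda^{2a+2b}.
\]
In particular it cannot happen for three blocks. By \eqref{eq:tau} we get $\tau_a\asymp\Lambda^{2b-2a-1}$ and $\tau_b\asymp\Lambda^{-1}$. So $\tau_a\ge1/\rho$ and $\tau_b\le\rho$, and the claim follows from Lemma~\ref{lem:function}(b).

At least $d+1$ inequalities are tight on every piece. Hence, if a piece has a point with $y$ in a sector, some buffer wall is tight on the whole edge of $R$ containing it. In particular $y\ne0$ along the route. The direction of $y$ therefore sweeps out an entire sector. For each of the $km-2$ edges of $\Pi_0$ in that sector, some piece has a point with $y$ in the open cone over it. On the edge of $R$ containing that piece, $y/t$ stays in this edge of $\Pi_0$. These edges of $R$ are distinct. They do not contain the endpoints of the route, so they are traversed completely.
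\end{proof}

The second lemma says that a route which keeps $y$ far from $b$ has to cross the $b$-th copy of $P$. Let $W_b=[\Lambda^{4b+1/2},\Lambda^{4b+3/2}]$.

\begin{lemma}\label{lem:block}
Let $\Lambda$ be sufficiently large. Consider a route along which $t$ stays in $W_b$ and goes from its lower to its upper end, and along which $y$ is far from $b$. Then the route contains at least $\lambda-1$ vertices.
\end{lemma}

\begin{proof}
By \eqref{eq:zbound} we have $|z|=O(\Lambda^{-2b}t)$ along the route.

For a wall of a block $a>b$, both $n_i\cdot y$ and $L_i(z)$ are $O(\Lambda^{4a-1/2})$, while $c_i\ge\Lambda^{4a}$. So it is not tight.

For a wall of a block $a<b$, both $L_i(z)$ and $c_i$ are $O(\Lambda^{-2}t)$. So if it is tight then $n_i\cdot(y/t)=1+O(\Lambda^{-2})$. No three of the lines $n_i\cdot y=1$ have a common point, because the $n_i$ are in strictly convex position. Hence at most two walls are tight among the buffers and the blocks $a<b$.

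It follows that at least $d-1$ walls of block $b$ are tight on each piece $e$. By \eqref{eq:adm} and Lemma~\ref{lem:function}(a), the corresponding facets of $P$ intersect in a vertex or an edge $F(e)$ of $P$. The same statement, applied at the vertex between two consecutive pieces $e$ and $e'$, shows that $F(e)\cap F(e')\ne\emptyset$.

At the start of the route $\tau_b\asymp\Lambda^{-1/2}$, and at its end $\tau_b\asymp\Lambda^{1/2}$. So the first of these faces contains $u$ and the last contains $v$. There are therefore at least $\lambda$ pieces.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apex}]
Given a route from $t=0$ to $t=t^*$, pass to a subroute $\Gamma$ that goes from $t=1$ to $t=t^*$ within this range. Let $\nu$ be the number of its vertices. For each $b$ let $\Gamma_b$ be the subroute that crosses $W_b$ and ends at the first visit to its upper end. The $\Gamma_b$ are disjoint, and they occur along $\Gamma$ in the order of $b$.

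Call block $b$ \emph{spoiled} if $\Gamma_b$ has a point at which $y$ is not far from $b$, and fix one such point for each spoiled block. Let $S$ be the number of spoiled blocks. By Lemma~\ref{lem:block},
\[
\nu\ge(T-S)(\lambda-1).
\]

List the spoiled blocks in increasing order. There are $k^2$ rounds, so at least $S-k^2$ pairs of consecutive entries lie in a common round. The two blocks of such a pair belong to different gaps, so Lemma~\ref{lem:buffer} applies to the part of $\Gamma$ between their two chosen points. These parts do not overlap. Hence
\[
\nu\ge(S-k^2)(km-2).
\]
Eliminating $S$ gives $\nu\ge\bigl(T-k^2-\nu/(km-2)\bigr)(\lambda-1)$, that is, $\nu\ge w$.
\end{proof}

\section{Non-Hirsch polytopes of dimension nine}\label{sec:proof}

\subsection{Joining the two constructions}

\begin{theorem}\label{thm:finite}
Let $P$, $m$, $\lambda$, $k$, $N$ and $w$ be as in Proposition~\ref{prop:apex}. There is a $(d+2)$-polytope with at most $16N+4d+4$ facets and diameter at least $2w+N-2$.
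\end{theorem}

\begin{proof}
Take $\Pi$, $L_i$, $c_i$ and $t^*$ from Proposition~\ref{prop:apex}, and then $\eps$ from Proposition~\ref{prop:spindle}. The walls in \eqref{eq:K} define the image of $R$ under the linear isomorphism $(y,z,t)\mapsto\delta(y,z/\eps,t)$, where we write $z/\eps=(q,r)$. Since $R\cap\{t\le t^*\}$ is bounded, we can choose $M$, independently of $\delta$, so that the gates and the box hold strictly on the image of this set. Thus $K$ coincides with the image of $R$ in the range $t\le\delta t^*$.

Finally take $\delta$ small and let $X$ be the polytope \eqref{eq:X}. As $\delta\to0$, the part of $K$ with $t\le\delta t^*$ shrinks to the origin. The inequalities of $B$ hold strictly near the point $(0,0,0,0)$, and those of $A$ near $(0,0,0,1)$. Hence the parts of $X$ with $\alpha\le\delta t^*$ and with $1-\alpha\le\delta t^*$ are both affinely isomorphic to $R\cap\{t\le t^*\}$.

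Consider a shortest path in $X$ from a vertex with $\alpha=0$ to a vertex with $\alpha=1$. By Proposition~\ref{prop:apex} it has at least $w$ vertices in each of these two parts. By Proposition~\ref{prop:spindle} it has at least $N-1$ vertices with $\eps^{1/2}\le\theta\le\eps^{-3/2}$. For small $\delta$ the three ranges are disjoint. So the path has at least $2w+N-1$ vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $m$, and take $P$ with diameter $\lambda=\Delta(d,m-d)$. As $k\to\infty$ we have $N\to\infty$ and $w/(8N)\to(\lambda-1)/m$. By Theorem~\ref{thm:finite},
\[
s(d+2)\ge\lim_{k\to\infty}\frac{2w+N-2}{16N+4d+4}=\frac{\Delta(d,m-d)-1}{m}+\frac1{16}.
\]
Now let $m\to\infty$.
\end{proof}

\subsection{The size of a counter-example}

We have not tried to keep the number of facets small. By Theorem~\ref{thm:sharp} we may apply Theorem~\ref{thm:finite} with $d=7$, $m=500$ and $\lambda\ge486$. For $k=70$ we get $N=173{,}950{,}000$ and $w>1.31\cdot10^9$. This gives a $9$-polytope with fewer than $2.784\cdot10^9$ facets and diameter greater than $2.793\cdot10^9$.

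Theorem~\ref{thm:main} does not need polytopes that meet the Hirsch bound exactly. A proof that $s(d)>15/16$ for $d=6$, $5$ or $4$ would give a counter-example in dimension $8$, $7$ or $6$, respectively. We do not know whether any of these inequalities holds. Since $s(3)=2/3$, the theorem cannot reach dimension five.

\end{document}
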